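# The Neumann–Siebenmann invariant of plumbed 3-manifolds: 10/8 inequalities and a counterexample to Neumann's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ue bounded the intersection forms of spin 4-manifolds with Seifert boundary in terms of the Neumann–Siebenmann invariant $\bar\mu$, and proved $0\le\kappa+\bar\mu\le 2$ for such boundaries. We extend both results to all plumbed rational homology spheres, with a correction term. The correction is necessary even for acyclic fillings: we construct a plumbed integral homology sphere with $\bar\mu=2$ that bounds a smooth integral homology ball. This disproves Neumann's conjecture that $\bar\mu$ is a homology cobordism invariant. The plumbing has $b^+=1$, which is optimal: we prove that $\bar\mu$ vanishes whenever the boundary of a negative definite plumbing bounds a spin rational homology ball.

## 1. Introduction

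Manifolds are smooth, compact and oriented. Let $\Gamma$ be a weighted forest with vertex set $V$, weights $e_v$ and nondegenerate intersection form. Let $P_\Gamma$ be the associated plumbing of disk bundles over spheres (the boundary sum over the components), and put $Y_\Gamma=\partial P_\Gamma$. We regard $V$ as a basis of $H_2(P_\Gamma;\mathbb Z)$.

Spin structures $\mathfrak s$ on $Y_\Gamma$ correspond to *Wu sets*: subsets $S\subset V$ such that $w=\sum_{v\in S}v$ satisfies $w\cdot v\equiv e_v \pmod 2$ for all $v\in V$. No two vertices of $S$ are adjacent, and $\mathfrak s$ extends over the complement of the spheres in $S$. The Neumann–Siebenmann invariant is
$$\bar\mu(Y_\Gamma,\mathfrak s)=\tfrac18\big(\sigma(\Gamma)-w\cdot w\big).$$
It depends only on $(Y_\Gamma,\mathfrak s)$, is additive under connected sum, and changes sign with the orientation. It is congruent to $\sigma(W)/8$ modulo $2\mathbb Z$ for every spin filling $W$ [Ne].

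### Previous results

Let $Y$ be a Seifert rational homology sphere over $S^2$, and let $W$ be a spin filling of $(Y,\mathfrak s)$. Ue [U22] proved
$$-b^-(W)\le \bar\mu(Y,\mathfrak s)-\sigma(W)/8\le b^+(W),\tag{1}$$
$$0\le\kappa(Y,\mathfrak s)+\bar\mu(Y,\mathfrak s)\le 2,\tag{2}$$
where $\kappa$ is Manolescu's invariant [M]. The strongest related results I know are the following.

* Dai, Sasahira and Stoffregen [DSS] computed the Seiberg–Witten Floer spectrum and $\kappa$ for almost rational (AR) plumbings. They also proved $\kappa+\bar\mu\le2\lceil n/2\rceil$ for sums of $n$ *projective* AR manifolds.
* Hakamada [H] combined this computation with the theorem of Hopkins, Lin, Shi and Xu [HLSX]. He obtained sharper forms of (1) for AR manifolds and their connected sums.
* For other plumbings there are inequalities involving the Betti numbers of an auxiliary spin orbifold [FFU, Sa2, U24, U26].

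When $W$ is a homology ball, (1) says that $\bar\mu(Y)=0$. Neumann conjectured in 1980 that $\bar\mu$ is a homology cobordism invariant of all plumbed homology spheres ([Ne]; see also [Sa1]). Dai and Stoffregen [DS] proved this for linear combinations of AR manifolds. The boundary of a general negative definite unimodular plumbing was known to have infinite order in the homology cobordism group if $\bar\mu<0$ [Sa1], or if $\bar\mu\ge b_2(P_\Gamma)$ [U26, Theorem 4].

### New results

A negative definite tree is *rational* if it is a resolution graph of a rational singularity or of a smooth point. Following [OSS], a forest has *type $n$* if changing at most $n$ weights makes every component rational. Every forest has some type. AR trees are the negative definite trees of type 1. Every Seifert manifold in (1) has a star-shaped graph of type 1.

Let $d$ be the Heegaard Floer correction term. Call a spin 3-manifold *elementary* if it is a connected sum in which each summand is, up to orientation, the boundary of an AR tree and satisfies $d=-2\bar\mu$. Boundaries of rational trees are elementary for every spin structure [Sti, DM]. Define
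$$\nu^\pm(Y,\mathfrak s)=\min\big(b^\pm(\Gamma)-b^\pm(\Gamma_0)\big).$$
The minimum is taken separately for each sign. It runs over forests $\Gamma$ representing $Y$, and induced subforests $\Gamma_0$ that contain the Wu set $S$ and whose boundary, with the spin structure given by $S$, is elementary.

These numbers are subadditive under connected sum, and $\nu^\pm(-Y)=\nu^\mp(Y)$. We show in Lemma 1 that if $\Gamma$ has type $n$, then
$$\nu^+\le b^+(\Gamma),\qquad \nu^-\le n-b^+(\Gamma).\tag{3}$$

Put $\Phi(1)=3$, and for $p\ge2$ put
$$\Phi(p)=\begin{cases}2p+2& p\equiv1,2,5,6\pmod 8,\\ 2p+3& p\equiv 3,4,7\pmod 8,\\ 2p+4&p\equiv0\pmod 8.\end{cases}$$

**Theorem A.** *Let $(Y,\mathfrak s)$ be any plumbed spin rational homology sphere.*

1. *Let $W$ be a spin filling, and write $\bar\mu(Y,\mathfrak s)-\sigma(W)/8=2p$ with $p\in\mathbb Z$. If $p>0$, then $b^+(W)+\nu^-\ge\Phi(p)$. If $p<0$, then $b^-(W)+\nu^+\ge\Phi(-p)$.*
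2. *We have*
$$-\max\{0,\,2\lceil \nu^+/2\rceil-2\}\ \le\ \kappa(Y,\mathfrak s)+\bar\mu(Y,\mathfrak s)\ \le\ 2\lceil\nu^-/2\rceil .$$

Theorem A contains (1), (2) and [H, Theorems 1.1 and 1.2]. It shows that (2) holds for every forest of type 2, and it removes the projectivity hypothesis from the bound in [DSS]. Its proof combines the plumbing cobordisms of [FFU, Sa2, U22] with the method of [H].

The main new results are the next two theorems. Let $\Gamma_*$ be the following tree with 19 vertices. The left branch occurs three times, for $i=1,2,3$, and $C_1,\dots,C_6$ all have weight $-2$.

```
 A_i(-2)              A_4(-2)               C_1
    |                    |                   |
 E_i(-1) -- Q(-11) -- E_4(-1) -- B_4(-3) -- C_2 -- C_3 -- C_4 -- C_5 -- C_6
    |
 B_i(-3)
```

**Theorem B.** *The manifold $Y_*=Y_{\Gamma_*}$ is an integral homology sphere that bounds a smooth integral homology ball. It satisfies*
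$$\bar\mu(Y_*)=2,\qquad b^+(\Gamma_*)=1,\qquad \nu^-(Y_*)=3 .$$
*In particular, Neumann's conjecture is false.*

**Corollary.**

1. *Every plumbed integral homology sphere $Y$ is homology cobordant to a plumbed homology sphere with any prescribed value of $\bar\mu$ in $\bar\mu(Y)+2\mathbb Z$.*
2. *None of the four inequalities in (1) and (2) holds for all plumbed homology spheres, even up to a universal additive constant.*
3. *Equality in Theorem A(1) is attained for $|p|=1,2,3$ with $W$ an integral homology ball.*

For definite plumbings there is no such example, however many bad vertices they have. Let $\underline d\le d\le\overline d$ be the involutive correction terms [HM].

**Theorem C.** *Let $\Gamma$ be any negative definite forest, and let $\mathfrak s$ be a spin structure on $Y=Y_\Gamma$. Then $\overline d=d\ge-2\bar\mu$, and*
$$\underline d(Y,\mathfrak s)=d(Y,\mathfrak s)\iff d(Y,\mathfrak s)=-2\bar\mu(Y,\mathfrak s).$$
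*Consequently, if $\bar\mu(Y,\mathfrak s)\neq0$, then no positive multiple of $(Y,\mathfrak s)$ bounds a spin rational homology ball.*

Thus an integral homology sphere that is the link of a normal surface singularity has infinite order in the homology cobordism group whenever $\bar\mu\ne0$. In particular this holds whenever its Rokhlin invariant is nonzero. This settles the range $0<\bar\mu<b_2(P_\Gamma)$ not covered by [Sa1] and [U26].

## 2. Proof of Theorem A

**Lemma 1.** *If $\Gamma$ has type $n$, then (3) holds for every spin structure on $Y_\Gamma$.*

*Proof.* We may assume that exactly $n$ weights are changed. Decreasing weights preserves rationality [Né1]. So we may also assume that the rational forest $\Gamma'$ is obtained by replacing each of these weights $e_v$ by $e_v-k_v$, with $k_v$ positive and even.

At each of these vertices of $\Gamma'$ attach a chain $v-u_v-t_v$, where $u_v$ has weight $0$ and $t_v$ has weight $k_v$. Call the result $\widetilde\Gamma$. By zero-chain absorption, $P_{\widetilde\Gamma}\cong P_\Gamma\,\#\,n(S^2\times S^2)$. Hence $\widetilde\Gamma$ represents $Y_\Gamma$, and $b^\pm(\widetilde\Gamma)=b^\pm(\Gamma)+n$.

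Since $k_v$ is even, the Wu condition at $t_v$ shows that $u_v$ lies in no Wu set. Let $\Gamma_0$ be obtained by deleting the vertices $u_v$. It consists of $\Gamma'$ and $n$ isolated positive vertices, so its boundary is elementary. We have $b^+(\Gamma_0)=n$ and $b^-(\Gamma_0)=|V|=b^+(\Gamma)+b^-(\Gamma)$. Subtracting gives (3). ∎

Let $G=\mathrm{Pin}(2)$, with its usual representations $\mathbb H$ and $\widetilde{\mathbb R}$. A *local map* between Floer spectra is a stable $G$-map that is a $G$-equivalence on $S^1$-fixed sets. Two spectra are *locally equivalent* if there are local maps in both directions. We use four known facts.

**(F1)** If $(Y_0,\mathfrak s_0)$ is elementary, then $SWF(Y_0,\mathfrak s_0)$ is locally equivalent to $S^{-\frac12\bar\mu(Y_0,\mathfrak s_0)\mathbb H}$.

For one AR summand with $d=-2\bar\mu$, this is proved in [DSS] (Theorem 1.2 and the discussion after Corollary 1.3). The general case follows because, up to local equivalence, orientation reversal corresponds to duality and connected sum to smash product [M, Sto]. Manolescu's ideal in $R(G)$ is invariant under local equivalence. Hence $Y_0$ is Floer $K_G$-split, and $\kappa(Y_0)=-\bar\mu(Y_0)$.

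**(F2)** [M] A spin filling $W'$ of $Y_0$ with $b_1(W')=0$ induces a stable $G$-map
$$S^{-\frac{\sigma(W')}{16}\mathbb H}\to S^{b^+(W')\widetilde{\mathbb R}}\wedge SWF(Y_0).$$
On $S^1$-fixed sets it is induced by a linear inclusion of codimension $b^+(W')$.

**(F3)** [Fu, HLSX] Let $p\geq1$. If a stable $G$-map $S^{p\mathbb H}\to S^{q\widetilde{\mathbb R}}$ restricts on $S^0$ to the standard inclusion, then $q\ge\Phi(p)$.

**(F4)** ([M]; see [U22, §2] for rational homology spheres.) Let $X$ be a spin cobordism from $Y_0$ to $Y$ with $b_1(X)=0$. Then
$$-2\lceil b^-(X)/2\rceil\le\kappa(Y_0)-\kappa(Y)-\sigma(X)/8\le2\lceil b^+(X)/2\rceil .$$
If $Y_0$ is Floer $K_G$-split and $b^+(X)>0$, the upper bound improves by 2.

*Proof of Theorem A.* Let $\Gamma_0\subset\Gamma$ be as in the definition of $\nu^\pm$. Put $Y_0=Y_{\Gamma_0}$ and $X=P_\Gamma\setminus\operatorname{int}P_{\Gamma_0}$.

The cobordism $X$ consists of 2-handles, so $b_1(X)=0$. It misses the Wu spheres, so it is a spin cobordism between the given spin structures. The two plumbings have the same Wu class. Therefore
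$$b^\pm(X)=b^\pm(\Gamma)-b^\pm(\Gamma_0),\qquad \bar\mu(Y)=\bar\mu(Y_0)+\sigma(X)/8.\tag{4}$$

By (F1) and (4), the middle term in (F4) equals $-\kappa(Y)-\bar\mu(Y)$. Choosing $\Gamma_0\subset\Gamma$ to realize $\nu^-$, and then to realize $\nu^+$, proves part 2.

For part 1, suppose $p>0$ and choose $X$ with $b^-(X)=\nu^-$. Then $W'=W\cup_Y(-X)$ is a spin filling of $Y_0$, and
$$q:=b^+(W')=b^+(W)+\nu^-,\qquad \bar\mu(Y_0)-\sigma(W')/8=2p .$$
Spin surgery on loops makes $b_1(W')=0$ without changing these numbers.

By (F1) there is a local map $SWF(Y_0)\to S^{-\frac12\bar\mu(Y_0)\mathbb H}$. After composing with the inverse of its fixed-point map, regarded as a stable $G$-equivalence of the sphere, we may assume it is the identity on $S^1$-fixed sets. Composing with (F2) gives a stable map $S^{p\mathbb H}\to S^{q\widetilde{\mathbb R}}$ that is the standard inclusion on $S^1$-fixed sets.

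Its restriction to $S^0$ is then stably $G$-homotopic to the standard inclusion. Indeed, the remaining cells of a suspension of $S^0$ are free, and their dimension modulo $G$ is less than the dimension of the target sphere, so there is no obstruction to a homotopy. Now (F3) gives $q\ge\Phi(p)$. The case $p<0$ follows by reversing orientations. ∎

## 3. Proof of Theorem B

We embed $P_{\Gamma_*}$ in $\mathbb{CP}^2\#18\overline{\mathbb{CP}}{}^2$ so that it carries all of $H_2$. The construction is an instance of the "cutting cycles" method of tom Dieck and Petrie for building homology planes [tDP]. I make no claim that the resulting open surface is new; the point is the value of $\bar\mu$ at infinity. Steps 1–4 use no gauge theory.

### Step 1. The tricuspidal quartic and its bitangent

Let $Q_0\subset\mathbb{CP}^2$ be the image of
$$\mathbb{CP}^1\ni t\longmapsto[x:y:z]=[\,2t^3+1:\ t^4+2t:\ t^2\,],$$
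and let $L_0$ be the line $z=0$. For $t\neq0,\infty$, the affine coordinates are $x=2t+t^{-2}$ and $y=t^2+2t^{-1}$. They satisfy
$$T^3-xT^2+yT-1=(T-t)^2(T-t^{-2}).$$
A cubic has at most one multiple root, so $(x,y)$ determines $t$. The values $t=0$ and $t=\infty$ give the distinct points $[1:0:0]$ and $[0:1:0]$ of $L_0$. Thus the parametrization is injective, and $Q_0$ has degree 4.

We have $x'=2(1-t^{-3})$ and $y'=tx'$. So the affine curve is smooth except at the three parameters $t_0$ with $t_0^3=1$. At such a parameter, $x'$ has a simple zero, and $(y-t_0x)'=(t-t_0)x'$ has a zero of order exactly two. These three points are therefore ordinary $(2,3)$-cusps.

Near $t=0$, in the chart $x=1$, the curve is $(y,z)=(2t+O(t^4),\,t^2+O(t^5))$. So $Q_0$ is smooth there and simply tangent to $L_0$. The symmetry $t\leftrightarrow t^{-1}$, $x\leftrightarrow y$ gives the same conclusion at $t=\infty$. The two curves have no other common point.

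### Step 2. Eighteen blow-ups

Every blow-up below is at the point of the current proper transform of $Q_0$ lying over the indicated point.

* **Over the $i$-th cusp ($i=1,2,3$), blow up three times.** The multiplicities of the quartic at the centres are $2,1,1$. We obtain exceptional curves $B_i,A_i,E_i$ of squares $-3,-2,-1$. The curve $E_i$ meets $A_i$, $B_i$ and the quartic transversely at three distinct points.
* **Over $t=0$, blow up twice.** We obtain $A_4,E_4$ of squares $-2,-1$. The curve $E_4$ meets $A_4$, the line and the quartic transversely at three distinct points.
* **Over $t=\infty$, blow up seven times.** We obtain a chain $C_1,\dots,C_7$, with $C_j^2=-2$ for $j\le6$ and $C_7^2=-1$. Only the first two centres lie on the line. The line meets this chain only in $C_2$, and the quartic meets it only in $C_7$.

Call the resulting surface $Z\cong\mathbb{CP}^2\#18\overline{\mathbb{CP}}{}^2$. Let $Q$ and $B_4$ be the proper transforms of $Q_0$ and $L_0$. They are disjoint smooth spheres, with
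$$Q^2=16-3(4+1+1)-2-7=-11,\qquad B_4^2=1-2-2=-3 .$$

Now **omit $C_7$**. The remaining 19 spheres meet transversely with dual graph $\Gamma_*$. A regular neighbourhood $P\subset Z$ of their union is therefore $P_{\Gamma_*}$.

### Step 3. The complement is acyclic

The hyperplane class $H$ and the 18 irreducible exceptional curves form a basis of $H_2(Z;\mathbb Z)$. The multiplicities of $C_1,\dots,C_7$ in the total transform of $Q_0$ are $1,2,3,4,5,6,7$. In the total transform of $L_0$ they are $1,2,2,2,2,2,2$. Hence, modulo the 17 exceptional curves contained in $P$,
$$[Q]\equiv4H-7C_7,\qquad [B_4]\equiv H-2C_7 .$$
Since
$$\det\begin{pmatrix}4&-7\\1&-2\end{pmatrix}=-1,$$
the map $H_2(P;\mathbb Z)\to H_2(Z;\mathbb Z)$ is an isomorphism. So $\Gamma_*$ is unimodular with $b^+=1$ and $b^-=18$, and $Y_*$ is an integral homology sphere.

Both $P$ and $Z$ are connected and have no odd homology. Thus $H_*(Z,P;\mathbb Z)$ is $\mathbb Z$ in degree 4 and zero otherwise. By excision and Lefschetz duality,
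$$W_*=-(Z\setminus\operatorname{int}P)$$
has the integral homology of a point. Its boundary is $Y_*$.

### Step 4. The value of $\bar\mu$

Take
$$S=\{Q,\ A_1,A_2,A_3,A_4,\ B_1,B_2,B_3,B_4,\ C_1\}.$$
No two of these vertices are adjacent, so the Wu condition holds at every vertex of $S$. It also holds at the other vertices:

* each $E_i$ has odd weight and three neighbours in $S$;
* $C_2$ has even weight and two neighbours in $S$;
* $C_3,\dots,C_6$ have even weight and no neighbour in $S$.

So $S$ is the Wu set, and $w\cdot w=-11-4\cdot2-4\cdot3-2=-33$. Therefore
$$\bar\mu(Y_*)=\frac{-17+33}{8}=2 .$$

### Step 5. The value of $\nu^-$

Let $\Gamma_0$ be obtained from $\Gamma_*$ by deleting $E_1,\dots,E_4$. It contains $S$. It consists of eight isolated negative vertices and a seven-vertex star centred at $C_2$.

The legs of the star have determinants $2,3,5$, and $-2+\frac12+\frac13+\frac45<0$. So the star is the negative definite graph of a quotient singularity, and is rational. Hence $\nu^-(Y_*)\le18-15=3$. Theorem A applied to $W_*$ gives $\nu^-(Y_*)\ge\Phi(1)=3$. This proves Theorem B. ∎

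*Proof of the Corollary.* For $p\in\mathbb Z$, let $pY_*$ be the connected sum of $|p|$ copies of $Y_*$, with the orientation reversed if $p<0$. It is plumbed and bounds a homology ball, so $\kappa(pY_*)=0$. On the other hand $\bar\mu(pY_*)=2p$. This proves part 2, and the manifolds $Y\#pY_*$ prove part 1.

For $p=1,2,3$, subadditivity gives $\nu^-(pY_*)\le3p=\Phi(p)$, so equality holds in Theorem A(1). Reversing orientation handles $p=-1,-2,-3$. ∎

## 4. Proof of Theorem C

We first prove a vanishing theorem for Némethi's lattice homology [Né2]. We then use it to determine the top degree of $HF^-$ together with its conjugation action. Coefficients are in $\mathbb F=\mathbb Z/2$.

### 4.1. A combinatorial lemma

Let $T$ be a forest with vertex set $V$. For $J\subset V$, let $\varepsilon(J)$ be the number of edges with both ends in $J$. Consider a function of the form
$$f(J)=c+\sum_{v\in J}a_v-\varepsilon(J),\qquad c,a_v\in\mathbb Z.\tag{5}$$
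For $m\in\mathbb Z$, define a chain complex $\mathcal C(f,m)$, possibly zero, as follows. Its basis consists of the subsets $I\subset V$ such that $f(J)\le m$ for all $J\subset I$. The empty set is allowed. The degree of $I$ is $|I|$, and $\partial I=\sum_{v\in I}(I\setminus v)$.

**Lemma 2.**

(a) *If $f(N)\le f(\emptyset)$ for some nonempty $N\subset V$, then $H_*(\mathcal C(f,m))=0$.*

(b) *In all cases, $H_q(\mathcal C(f,m))=0$ for $q>m-\min f$.*

*Proof.* We use induction on $|V|$. The case $V=\emptyset$ is clear.

Choose a vertex $v$ of valence at most one. For $J\subset V\setminus v$, put $f_0(J)=f(J)$ and $f_1(J)=f(J\cup v)$. Both functions have the form (5) on $T\setminus v$, and
$$a_v-1\le f_1-f_0\le a_v,\qquad f_1(\emptyset)=f_0(\emptyset)+a_v .$$

Suppose $a_v\le0$. Then $f_1\le f_0$, so adjoining $v$ to a basis element gives a basis element. The map sending $I$ to $I\cup v$ if $v\notin I$, and to $0$ otherwise, is a chain contraction. Both claims follow.

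Suppose $a_v\ge1$. Then $f_1\ge f_0$. Separating basis elements according to whether they contain $v$ gives an exact sequence
$$0\to\mathcal C_*(f_0,m)\to\mathcal C_*(f,m)\to\mathcal C_{*-1}(f_1,m)\to0.\tag{6}$$

For (a), the set $N'=N\setminus v$ is nonempty, because $f(\{v\})>f(\emptyset)$. We have
$$f_0(N')\le f(N)\le f_0(\emptyset),\qquad f_1(N')\le f_0(N')+a_v\le f_1(\emptyset).$$
By induction both outer complexes in (6) have zero homology. So does the middle one.

For (b), by (a) we may assume that $f(N)>f(\emptyset)$ for every nonempty $N$. Then $\min f_0=\min f$ and $\min f_1\ge\min f+1$. If $q>m-\min f$, induction gives $H_q(\mathcal C(f_0,m))=0$ and $H_{q-1}(\mathcal C(f_1,m))=0$. Now apply (6). ∎

### 4.2. Sublevel sets in the lattice

Let $\Gamma$ be a negative definite tree, and let $\mathfrak s$ have Wu set $S$ and Wu class $w$. The spin$^c$ structures on $P=P_\Gamma$ extending $\mathfrak s$ have first Chern classes dual to $K_x=w+2x$, for $x\in\mathbb Z^V$. Put
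$$\chi(x)=-\tfrac12(x\cdot x+w\cdot x)\in\mathbb Z,\qquad h=\chi-\min\chi\ge0,\qquad D=-2\bar\mu+2h(0).$$
Since $K_x^2=w^2-8\chi(x)$ and $\chi(0)=0$, we have
$$\tfrac14\big(K_x^2+|V|\big)=D-2h(x).\tag{7}$$

For $J\subset V$ write $1_J=\sum_{v\in J}v$. Let $(x,I)$ be the unit cube in $\mathbb R^V$ with vertices $x+1_J$, for $J\subset I$. Let $R_m$ be the finite complex formed by the cubes on all of whose vertices $h\le m$.

**Proposition 3.** *$H_q(R_m;\mathbb F)=0$ for $q>m$.*

*Proof.* The cellular differential is
$$\partial(x,I)=\sum_{v\in I}\big[(x,I\setminus v)+(x+v,I\setminus v)\big].$$
Filter the complex by the sum of the coordinates of $x$. The associated graded complex is $\bigoplus_x\mathcal C(f_x,m)$, where
$$f_x(J)=h(x+1_J)=h(x)+\sum_{v\in J}\big(h(x+v)-h(x)\big)-\varepsilon(J).$$
Each $f_x$ has the form (5) and is nonnegative. Apply Lemma 2(b). ∎

The involution $j(x)=-w-x$ satisfies $K_{j(x)}=-K_x$. By (7) it preserves $h$, and hence each $R_m$.

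**Lemma 4.** *Some component of $R_0$ is $j$-invariant if and only if $h(0)=0$.*

*Proof.* By Proposition 3, each component of $R_0$ has Euler characteristic 1, and so has an odd number of cells. An invariant component therefore contains an invariant cube. The centre of that cube is the unique fixed point $-w/2$ of $j$. So the cube is $(-w,S)$, which has $0$ as a vertex. Thus $h(0)=0$.

Conversely, no two vertices of $S$ are adjacent, so $\chi(-1_J)=0$ for all $J\subset S$. If $h(0)=0$, the invariant cube $(-w,S)$ therefore lies in $R_0$. ∎

### 4.3. The top degree of Floer homology

Normalize gradings so that the generator $1\in HF^-(S^3)$ has degree 0. Let
$$\xi_x=F^-_{P,K_x}(1)\in HF^-(Y,\mathfrak s),$$
where $P$ is punctured and viewed as a cobordism from $S^3$ to $Y$. We use the following known facts. Completion in $U$ does not affect homogeneous parts, so we omit it from the notation.

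**(H1)** [OS1, OS2] The class $\xi_x$ has degree $\frac14(K_x^2+|V|)$. Since $P$ is negative definite, $\xi_x$ has nonzero image in $HF^\infty(Y,\mathfrak s)\cong\mathbb F[U,U^{-1}]$. The conjugation involution satisfies $\iota_*\xi_x=\xi_{j(x)}$.

**(H2)** [OSS, Theorem 1.1 and §4] The cube filtration of the link surgery complex of $\Gamma$ gives a spectral sequence converging to $HF^-(Y,\mathfrak s)$. Its $E_2$-page is lattice homology, compatibly with absolute gradings. In our notation the lattice generator $U^i[K_x,I]$ has degree $D+|I|-2\big(i+\max_{J\subset I}h(x+1_J)\big)$. Hence
$$E_2=\bigoplus_{q,m\ge0}H_q(R_m;\mathbb F),$$
with $H_q(R_m)$ in filtration $q$ and degree $D+q-2m$.

**(H3)** [MO, Theorem 14.3, for the empty sublink] The subcomplex of filtration zero consists of one copy of $CF^-(S^3)$ for each $K_x$. The inclusions of these copies induce the maps $F^-_{P,K_x}$.

**Proposition 5.** *The group $HF^-(Y,\mathfrak s)$ vanishes in degrees above $D$. For a vertex $x$ of $R_0$, the class $\xi_x$ depends only on the component of $R_0$ containing $x$. These classes, one for each component, form a basis in degree $D$.*

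*Proof.* By Proposition 3, a nonzero summand $H_q(R_m)$ has $q\le m$, so its degree is at most $D-m$. Thus $E_2$ vanishes above degree $D$. In degree $D$ it equals $H_0(R_0)$, which lies in filtration zero.

No differential leaves filtration zero, and nothing in degree $D+1$ can hit this group. Hence the dimension of $HF^-_D(Y,\mathfrak s)$ is the number of components of $R_0$, and all of $HF^-_D$ comes from filtration zero. By (H3) and (7), it is spanned by the classes $\xi_x$ with $h(x)=0$.

It remains to check that $\xi_x=\xi_{x+v}$ when $h(x)=h(x+v)=0$. This is the usual adjunction relation. The two spin$^c$ structures agree outside the disk bundle $P_v$, and their restrictions to $P_v$ have equal squares. Since $P_v$ is negative definite with lens space boundary, both maps for $P_v$ send $1$ to the unique nonzero element of the same degree and spin$^c$ structure. The composition law gives $\xi_x=\xi_{x+v}$.

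So one class from each component spans $HF^-_D$. By the dimension count, these classes form a basis. ∎

### 4.4. Conclusion

We use these properties of the involutive correction terms [HM, HMZ].

* $\underline d$ is the largest degree of an $\iota_*$-invariant homogeneous class in $HF^-$ that is not $U$-torsion.
* $\overline d\in d+2\mathbb Z_{\ge0}$ is the degree of a nonzero element of $HFI^-$. There is an exact sequence $HF^-_r\to HFI^-_r\to HF^-_{r-1}$.
* For connected sums,
$$\underline d(Y_1)+\underline d(Y_2)\le\underline d(Y_1\#Y_2)\le\underline d(Y_1)+\overline d(Y_2),\qquad \overline d(Y_1\#Y_2)\le\overline d(Y_1)+\overline d(Y_2).\tag{8}$$
* If $(Y,\mathfrak s)$ bounds a spin rational homology ball, then $\underline d=d=0$.

First let $\Gamma$ be a tree. Proposition 5 and (H1) give
$$d=D=-2\bar\mu+2h(0)\ge-2\bar\mu .$$
The exact sequence shows that $HFI^-$ vanishes in degrees at least $D+2$. Hence $\overline d=d$.

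Every basis element in Proposition 5 maps to the nonzero element of $HF^\infty$ in degree $D$. So a class of degree $D$ is nontorsion exactly when it is the sum of an odd number of basis elements. The involution $\iota_*$ permutes this basis as $j$ permutes the components of $R_0$. An invariant nontorsion class of degree $D$ therefore exists exactly when some component is $j$-invariant. By Lemma 4,
$$\underline d=d\iff h(0)=0\iff d=-2\bar\mu .$$

Now let $\Gamma$ be a forest, so that $Y=Y_1\#\cdots\#Y_k$ with each $Y_i$ given by a tree. Additivity of $d$ and $\bar\mu$, together with (8), gives $\overline d(Y)=d(Y)\ge-2\bar\mu(Y)$.

If $d(Y)=-2\bar\mu(Y)$, the same equality holds for every summand. Then $\underline d(Y_i)=d(Y_i)$ for all $i$, and (8) gives $\underline d(Y)=d(Y)$. Otherwise some summand, say $Y_1$, has $\underline d(Y_1)<d(Y_1)$. In that case
$$\underline d(Y)\le\underline d(Y_1)+\sum_{i>1}\overline d(Y_i)<d(Y).$$
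This proves the equivalence in Theorem C.

Finally, suppose that $n(Y,\mathfrak s)$ bounds a spin rational homology ball for some $n\ge1$. This manifold is the boundary of a negative definite forest, and it has $\underline d=d=0$. The equivalence gives $n\bar\mu(Y,\mathfrak s)=0$. ∎

**Remark.** I do not claim that Theorem A(1) is sharp for $|p|\ge4$; for $Y=S^3$ the optimal bound is the subject of the 11/8 conjecture. Theorem C also leaves open whether two homology cobordant boundaries of negative definite plumbings must have the same $\bar\mu$.
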